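\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{algorithmic}
\usepackage{algorithm}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\ZPP}{\mathsf{ZPP}}
\newcommand{\Yh}{\widehat{Y}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\cons}{\mathcal{C}}
\newcommand{\vars}{\mathcal{V}}
\newcommand{\first}{\operatorname{first}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Nearly Optimal Hardness for Uniform Buy-at-Bulk\\ and Network Design with Coverage Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the approximability of uniform buy-at-bulk network design, and of network design with coverage costs, up to a factor of $O(\log\log n)$. Tree embeddings give an $O(\log n)$ approximation for both problems in $n$-vertex graphs. We show that both are hard to approximate within $\Omega(\log n/\log\log n)$ unless $\NP=\ZPP$. For uniform buy-at-bulk this improves upon the $\log^{1/4-\epsilon}n$ hardness of Andrews (2004), and does so under a weaker assumption. For coverage costs the bound holds even with a single source, so the $O(\log n)$ approximation of Hayrapetyan, Swamy, and Tardos (2005) for single-source submodular costs is nearly optimal. Our instances have sunflower demands and unweighted graphs in which every vertex is a terminal. For this class, studied by Barman, Chawla, and Umboh (2013), we give a matching algorithm: with $g$ commodities, the threshold is $\Theta(\log g/\log\log g)$.

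The main tool is a construction that we call thickening. It glues many copies of a graph together so that a chosen set of edges is heavily shared among the copies, and yet no copy offers a shortcut to another. The gluing pattern comes from a finite quotient of a graph product of cyclic groups.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Traffic is usually cheaper to carry on a common route than on separate ones. In a physical network the savings come from the price of capacity, which grows more slowly than the capacity itself. In a data network they also come from the traffic: a link that is asked to carry the same packet for many users needs to carry it only once. In either case the designer must weigh the savings on a shared route against the detours needed to reach it. The standard way to do this is to embed the network into a random tree, where routes are unique~\cite{AA97,Bartal96,FRT04}. In an $n$-vertex network this loses a factor of $O(\log n)$, whatever form the savings take. Is the loss a defect of the method, or is it inherent in the problem?

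We study this question in two models. In {\em uniform buy-at-bulk network design}~\cite{SCRS97,AA97} we must route traffic between given pairs of vertices, and an edge with $x$ units of traffic costs $f(x)$ per unit length, for one concave function $f$. Andrews~\cite{Andrews04} showed that this problem has no $O(\log^{1/4-\epsilon}n)$ approximation unless $\NP\subseteq\mathsf{ZPTIME}(n^{\operatorname{polylog}n})$, and his bound has stood since 2004. In {\em network design with coverage costs}~\cite{BC12,BCU13} each of $g$ commodities has a set of terminals and a set of packets, and an edge is charged for the distinct packets that cross it. Barman, Chawla, and Umboh~\cite{BCU13} gave a $2$-approximation when the packet sets are laminar. They also considered {\em sunflower demands}, in which some packets are wanted by all commodities and the rest are private. For these they gave an $O(\log g)$ approximation in unweighted graphs in which every vertex is a terminal. They asked how far such results extend to other non-laminar costs, including the hierarchical costs for which facility location has a constant factor approximation.

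We show that nearly all of the logarithmic loss is inherent. Unless $\NP=\ZPP$, uniform buy-at-bulk is hard to approximate within $\Omega(\log n/\log\log n)$, already for unit lengths, unit demands, and a cost function of the form $f(x)=\mu+x$ for $x>0$ (Theorem~\ref{thm:pairs}). This problem is a special case of sunflower demands, so the bound applies to coverage costs as well.

For coverage costs the same bound holds when all commodities share a source (Theorem~\ref{thm:rooted}). Here the two models differ sharply, since single-source uniform buy-at-bulk has a constant factor approximation~\cite{GMM09}. Single-source network design with submodular costs has had an $O(\log n)$ approximation since it was introduced by Hayrapetyan et al.~\cite{HST05}, and to our knowledge no superconstant hardness was known for it. Finally, both of our lower bounds hold in the restricted sunflower setting of~\cite{BCU13}. A variant of the algorithm in that paper achieves $O(\log g/\log\log g)$ (Theorem~\ref{thm:upper}), so in that setting our bounds are tight up to constant factors.

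Our reduction has two steps. Write $\gamma$ for the gap we are aiming at. The first step encodes a constraint system in a graph that we call a {\em template}. It has {\em paid} edges, which stand for values of variables, and {\em free} edges, which string the paid edges together into routes. If the system is satisfiable, a small set of paid edges gives every terminal a route of constant length. If it is far from satisfiable, then even $\gamma$ times as many paid edges leave most terminals without a path of length $\gamma$. This step follows the random construction of Andrews~\cite{Andrews04}. We use a closure argument to account for paths that stray through the routes of other terminals, and this lets us keep the routes at constant length and the template at size $\gamma^{O(\gamma)}$ times a polynomial.

The main difficulty is that a uniform instance has no free edges. An edge that serves one commodity can be made cheap only by making it short. But then a path of modest length can have very many edges, and the instance has to be tree-like up to a much larger radius, which we cannot afford. In the second step we instead keep all edges at unit length and make the free edges cheap by {\em sharing} them. We take many copies of the template and glue them so that each free edge is common to $q$ copies, while the paid edges stay private. A careless gluing would let a commodity leave its own copy, use paid edges bought for other copies, and return. We avoid this by indexing the copies with the elements of a group. Every vertex of the template gets a cyclic group of order $q$, and the groups of two vertices commute when a free edge joins them. If there are no other relations, then every path can be projected into a given copy using only free edges and the paid edges of that copy that were already on the path. This group is infinite, but it has a faithful representation by $6\times6$ matrices. Evaluating the matrices in a finite field gives a quotient that is exact up to radius $\gamma$ and has size only $\gamma^{O(\gamma)}$ times a polynomial.

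We leave open the remaining factor of $\log\log n$ for general instances. We also leave open whether the first step, which is the only randomized one, can be derandomized to give the same bounds under $\mathsf{P}\neq\NP$.

\subsection{Connections to other network optimization problems}

Uniform buy-at-bulk is easier for some cost functions than for others. The rent-or-buy function $\min\{x,\mu\}$ admits a constant factor approximation even with many sources~\cite{GKPR07}. Our function $\mu+x$ is within a factor of two of $\mu\lceil x/\mu\rceil$, so our hardness also covers networks built from a single type of cable.

In non-uniform buy-at-bulk each edge has its own cost function. Andrews~\cite{Andrews04} proved $\log^{1/2-\epsilon}n$ hardness for this more general problem, and Chuzhoy et al.~\cite{CGNS08} proved $\Omega(\log\log n)$ hardness for its single-source case. Gholami and Hajiaghayi~\cite{GH26} recently gave an improved approximation for the non-uniform problem, together with an $\Omega(\log g/\log\log g)$ integrality gap for its natural linear program. That gap is not a hardness result, and it uses unrelated buying and routing costs. Constraint graphs of large girth were used by Dinitz et al.~\cite{DKR16} to prove hardness for spanners of a prescribed stretch. In our setting the stretch is not prescribed, so we need a gap in size and in stretch at the same time.

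Facility location has constant factor approximations when opening costs have a sunflower structure~\cite{SSL04} or a hierarchical one~\cite{ST10}. With a common submodular opening cost it has an $O(\log\log n)$ approximation~\cite{AABBGST24}, which was recently matched by a lower bound~\cite{ENN26}. The cost function in Theorem~\ref{thm:rooted} is a hierarchy with two levels, so none of these guarantees carries over to network design.

The ingredients of thickening come from geometric group theory. Graph products and their normal form are due to Green~\cite{Green90}. Gluing copies of a space along cosets is the construction that Davis~\cite{Davis98} uses to realize buildings, and our projection is a version of the usual projection onto a chamber. Linear representations of graph products were studied by Hsu and Wise~\cite{HW99}. We need a representation whose dimension does not grow with the graph, and we construct one directly.

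\section{Problem Definition}
\label{sec:prelim}

An instance of network design with coverage costs consists of an undirected graph $G=(V,E)$ with edge costs $c_e$ and $n$ vertices, and $g$ commodities. Commodity $j$ has a terminal set $X_j\subseteq V$ with $|X_j|\ge2$ and a set $D_j$ of packets. A solution picks a tree $T_j$ containing $X_j$ for every $j$, and its cost is
\[
\sum_{e\in E}c_e\Bigl|\bigcup_{j:\,e\in T_j}D_j\Bigr|.
\]
For a subgraph $H$ we write $|H|$ for its number of edges. All distances below count edges.

\paragraph{Sunflower demands.}
In this setting $D_j=P\cup P_j$, where $P,P_1,\dots,P_g$ are pairwise disjoint. In an unweighted graph the cost is then $|P|\,|\bigcup_jT_j|+\sum_j|P_j|\,|T_j|$. We call an instance {\em basic} if $G$ is connected and unweighted, $V=\bigcup_jX_j$, and the demands form a sunflower with $|P_j|=1$ for all $j$. Writing $\mu=|P|$, the cost of a solution to a basic instance is
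\begin{equation}
\label{eq:cost}
\mu\,\Bigl|\bigcup_jT_j\Bigr|+\sum_j|T_j|.
\end{equation}

\paragraph{Pairs and single sources.}
A basic instance in which every $X_j$ is a pair is an instance of uniform buy-at-bulk with unit demands, with $f(0)=0$ and $f(x)=\mu+x$ for $x>0$.

An instance is {\em rooted} if some vertex $o$ belongs to every $X_j$. In the single-source problems of~\cite{HST05,BC12}, each client picks its own path to $o$, and an edge pays for the set of clients that use it. A rooted instance takes this form if we create a client with packet set $D_j$ at each vertex of $X_j\setminus\{o\}$. Trees give paths, and the paths of the clients of $j$ contain a tree for $X_j$, so the optimal cost is unchanged.

\paragraph{Templates.}
A {\em template of order $\gamma$} is a simple graph $Y$ whose edges are divided into {\em paid} and {\em free} edges, together with a collection of disjoint vertex sets called {\em stars}. A star consists of $\gamma+1$ {\em terminals}: one {\em center} and $\gamma$ {\em leaves}. We require that $V(Y)=U\mathbin{\dot\cup}W$, that every free edge joins $U$ to $W$, and that every vertex of $W$ has exactly two free edges. We also require that every vertex has a free edge and is connected in $Y$ to some center. We write $R$ for the total number of leaves and $\phi$ for the number of free edges. Two vertices joined by a free edge are {\em free neighbors}.

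For a set $F$ of paid edges, $Y[F]$ is the subgraph formed by $F$ and all of the free edges. We say that $F$ {\em isolates} a leaf $s$ if every other terminal of the star of $s$ is at distance more than $\gamma$ from $s$ in $Y[F]$.

\section{A nearly logarithmic lower bound for the sunflower demands setting}
\label{sec:main}

Our lower bounds rest on two lemmas. The first provides hard templates, and is proved in Section~\ref{sec:template}.

\begin{lemma}
\label{lem:template}
There are a constant $\lambda$ and a randomized polynomial time algorithm with the following behavior. Let $\Psi$ be a 3SAT formula of sufficiently large size $N$, and let $\gamma=\lfloor\log N/\log\log N\rfloor$. The algorithm either gives up, or outputs a template $Y$ of order $\gamma$ and a positive integer $B$ such that:
\begin{enumerate}
\item[(i)] $Y$ has maximum degree $\gamma^{O(1)}$, and $B\le R\le\phi\le\gamma^{O(1)}B$.
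\item[(ii)] If $\Psi$ is satisfiable, there is a set $F$ of at most $B$ paid edges such that every leaf is within distance $\lambda$ of its center in $Y[F]$.
\end{enumerate}
Moreover, if $\Psi$ is unsatisfiable, then with probability at least $1/2$ the algorithm does not give up and the following holds.
\begin{enumerate}
\item[(iii)] Every set of at most $\gamma B$ paid edges isolates at least $R/2$ leaves.
\end{enumerate}
\end{lemma}

The second lemma is our main technical result, and is proved in Section~\ref{sec:thick}.

\begin{lemma}[Thickening]
\label{lem:thick}
Let $Y$ be a template of maximum degree $\Delta$, let $q$ be a prime, and let $\ell\ge1$ be an integer. In time $(|V(Y)|(\Delta q)^\ell)^{O(1)}$ we can construct a set $Q$ and a simple graph $\Yh$ with the following properties.
\begin{enumerate}
\item[(a)] For each $x\in V(Y)$ and $h\in Q$ there is a vertex $[x,h]$, called a copy of $x$. Each $x$ has exactly $|Q|/q$ distinct copies, and copies of different vertices are different.
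\item[(b)] For each paid edge $e=xy$ and each $h\in Q$ there is an edge $e_h$ joining $[x,h]$ and $[y,h]$. These edges are all distinct.
\item[(c)] There are $2\phi|Q|/q$ other edges, called spokes. For each free edge $xy$ and each $h\in Q$, a path of two spokes joins $[x,h]$ and $[y,h]$. Every vertex of $\Yh$ lies on such a path.
\item[(d)] Let $H$ be a subgraph of $\Yh$, let $h\in Q$, and let $F_h=\{e:e_h\in H\}$. If $[x,h]$ and $[y,h]$ are within distance $\ell$ in $H$, then $x$ and $y$ are within distance $\ell$ in $Y[F_h]$.
\end{enumerate}
\end{lemma}

We first derive our two lower bounds from these lemmas.

\begin{theorem}
\label{thm:pairs}
There is a constant $c>0$ such that, unless $\NP=\ZPP$, uniform buy-at-bulk network design has no polynomial time $(c\log n/\log\log n)$-approximation. This holds for basic instances in which every terminal set is a pair, and it also holds with $g$ in place of $n$.
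\end{theorem}

\begin{theorem}
\label{thm:rooted}
There is a constant $c>0$ such that, unless $\NP=\ZPP$, single-source network design with coverage costs has no polynomial time $(c\log n/\log\log n)$-approximation. This holds for rooted basic instances, and it also holds with $g$ in place of $n$.
\end{theorem}

The two proofs start in the same way. Let $Y$ and $B$ be the output of Lemma~\ref{lem:template}. Choose a prime $q$ with $2\phi/B\le q\le4\phi/B$, and apply Lemma~\ref{lem:thick} with $\ell=\gamma$. Since $\Delta q=\gamma^{O(1)}$ and $\gamma^\gamma\le N$, this takes time $N^{O(1)}$. The graph $\Yh$ has at most $B|Q|$ spokes, and so at most $2B|Q|$ vertices. Set $\mu=\lceil R/B\rceil$, so that $R\le\mu B\le2R$.

\begin{fact}
\label{fact:yes}
If $\Psi$ is satisfiable, then $\Yh$ has a subgraph $H^*$ with $|H^*|\le2B|Q|$ that contains all of the spokes, and in which $[s,h]$ is within distance $2\lambda$ of $[t,h]$ for every leaf $s$ with center $t$ and every $h\in Q$.
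\end{fact}

To see this, take the spokes and the edges $e_h$ with $h\in Q$ and $e$ in the set $F$ from~(ii). The next fact follows from~(iii) and~(d), according to whether or not $|F_h|>\gamma B$.

\begin{fact}
\label{fact:no}
Suppose that~(iii) holds, and let $H$ be a subgraph of $\Yh$. For every $h\in Q$, either $\mu|F_h|\ge\gamma R$, or there are at least $R/2$ leaves $s$ such that $[s,h]$ is at distance more than $\gamma$ in $H$ from $[x,h]$ for every other terminal $x$ of the star of $s$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Create a commodity $\{[s,h],[t,h]\}$ for every leaf $s$ with center $t$ and every $h\in Q$. Also create a commodity for the two ends of each spoke, so that every vertex is a terminal. If $\Yh$ is disconnected, join its components by bridges. No simple path between the terminals of a commodity uses a bridge. This defines a basic instance with parameter $\mu$.

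If $\Psi$ is satisfiable, we route along shortest paths in $H^*$. By~\eqref{eq:cost} the cost is at most
\[
2\mu B|Q|+2\lambda R|Q|+B|Q|\le(2\lambda+5)R|Q|.
\]
Now suppose that~(iii) holds. Take any solution, and let $H$ consist of the edges of $\Yh$ that it uses. Charge to each $h\in Q$ the quantity $\mu|F_h|$ and the sizes of the trees of the $R$ commodities indexed by $h$. By~(b) the total charge is at most the cost. By Fact~\ref{fact:no} each $h$ is charged at least $\gamma R/2$. So the cost is at least $\gamma R|Q|/2$.

The ratio between the two bounds is $\Omega(\gamma)$, and $n,g\le N^{O(1)}$. Hence, for small enough $c$, an approximation as in the theorem separates the two cases. We declare $\Psi$ satisfiable if the algorithm of Lemma~\ref{lem:template} gives up, or if the solution found costs less than $\gamma R|Q|/2$. We are always right on satisfiable formulas, and we are right with probability at least $1/2$ on unsatisfiable ones. Thus $\NP\subseteq\mathsf{coRP}$, which implies $\NP=\ZPP$.
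\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rooted}]
Add a vertex $o$ to $\Yh$, and join it to every copy of every center by a new path of $\gamma$ edges. There are $(R/\gamma)(|Q|/q)$ such paths, with $R|Q|/q\le B|Q|/2$ edges in all. The resulting graph is connected, and its spanning trees have at most $3B|Q|$ edges. For each star and each $h\in Q$, create a commodity whose terminals are $o$ and the vertices $[s,h]$ for the leaves $s$ of the star. Create one more commodity whose terminal set is the entire vertex set. This defines a rooted basic instance with parameter $\mu$.

Suppose that $\Psi$ is satisfiable. For a star with center $t$ and for $h\in Q$, we connect the $\gamma$ vertices $[s,h]$ to $[t,h]$ in $H^*$ and continue to $o$. This uses at most $(2\lambda+1)\gamma$ edges. For the last commodity we use any spanning tree. At most $6B|Q|$ distinct edges are used, so the cost is at most
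\[
6\mu B|Q|+(2\lambda+1)R|Q|+3B|Q|\le(2\lambda+16)R|Q|.
\]

Now suppose that~(iii) holds. Take any solution, let $H$ consist of the edges of $\Yh$ that it uses, and fix $h\in Q$ with $\mu|F_h|<\gamma R$. Consider the leaves given by Fact~\ref{fact:no}. A simple path between two vertices of $\Yh$ that leaves $\Yh$ has at least $2\gamma$ edges. So within the tree of a commodity indexed by $h$, the copies of these leaves are at distance more than $\gamma$ from each other, and at distance at least $\gamma$ from $o$. The first $\lfloor\gamma/2\rfloor$ edges of their tree paths to $o$ are therefore disjoint. Hence the trees indexed by $h$ have total size at least $(R/2)\lfloor\gamma/2\rfloor\ge\gamma R/6$. Charging as before, the cost is at least $\gamma R|Q|/6$. The gap is again $\Omega(\gamma)$, and we conclude as in the previous proof.
\end{proof}

\section{A hard template}
\label{sec:template}

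In this section we prove Lemma~\ref{lem:template}. We start from the following theorem of Dinur, Fischer, Kindler, Raz, and Safra.\footnote{They prove it for quadratic equations over a field $\mathbb F$ of size up to $2^{\log^\beta N}$, for any fixed $\beta<1$, with soundness $2/|\mathbb F|$ and a number of variables per equation that depends only on $\beta$. We take $\beta=1/2$ and a field of polylogarithmic size. See also the discussion in~\cite[Section 1]{DHK15}.}

\begin{theorem}[\cite{DFKRS11}]
\label{thm:pcp}
There is a constant $L$ such that the following holds for every constant $C>0$. A 3SAT formula $\Psi$ of size $N$ can be transformed in polynomial time into a list $\cons$ of constraints on a set $\vars$ of variables. The variables range over an alphabet $\Sigma$ of size $(\log N)^{O(1)}$, and each constraint involves at most $L$ of them. If $\Psi$ is satisfiable, some assignment satisfies all of the constraints. Otherwise every assignment satisfies at most a $(\log N)^{-C}$ fraction of them.
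\end{theorem}

We use $C=2L+1$, so that in the unsatisfiable case the fraction is at most $\delta:=\gamma^{-2L-1}$. Let $d_v$ be the number of constraints that involve variable $v$. We may assume that $d_v\ge1$ for all $v$, and that every constraint involves some variable and has a satisfying assignment.\footnote{If a constraint has none, then $\Psi$ is unsatisfiable. We can then replace the system by the $1/\delta$ constraints $v=b$, $b\in\Sigma$, on a single variable $v$ with $|\Sigma|=1/\delta$.} Each constraint has at most $k:=|\Sigma|^L=\gamma^{O(1)}$ satisfying assignments.

\subsection{Construction}

Let $M=8L\gamma k$, and let $m\ge5$ be the smallest integer with $\gamma^{m-4}\ge2\mathrm{e}^3M$. Since $M=\gamma^{O(1)}$, we have $m=O(1)$. Set
\[
\tau=\max\bigl\{80(mM)^{4\gamma+2},\ (40|\Sigma||\vars|)^2\bigr\}=N^{O(1)},\qquad
n_v=d_v\tau,\qquad B=\sum_vn_v .
\]
Note that $\tau|\cons|\le B\le L\tau|\cons|$.

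For each variable $v$ and value $b\in\Sigma$ we create a {\em pool} $(v,b)$ of $n_v$ paid edges. All paid edges are vertex-disjoint. For each constraint we create $8L\tau$ stars on new vertices. The total number of leaves is
\[
R_0=8L\tau\gamma|\cons|\ge8\gamma B.
\]

Each leaf $s$ gets one {\em route} for each satisfying assignment $a$ of its constraint. For each variable $v$ of the constraint, the route draws a {\em block} of $m$ edges from the pool $(v,a_v)$. All draws are uniform and independent. The route starts at $s$, traverses the drawn edges one after another, and ends at the center of the star. Each of the gaps along the way is filled with a new path of two free edges. The middle vertices of these paths form $W$, and all other vertices form $U$. A route has at most $3Lm+2=O(1)$ edges, and we let $\lambda$ be a constant bounding this quantity. Observe that a star makes at most $mM$ draws, and that the pool $(v,b)$ supplies at most $Mn_v$ blocks.

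Let $I$ be the bipartite multigraph on stars and paid edges that has one link for each draw. We delete every star that lies on a cycle of length at most $4\gamma+2$ in $I$, including cycles of length two, together with its routes. We then delete the paid edges that lie on no remaining route. What is left is the template $Y$. We give up if more than a quarter of the stars were deleted, or if some paid edge was drawn more than $\Delta_0:=\lceil6mM+\log_2(10|\Sigma|B)\rceil$ times.

\subsection{Analysis}

Suppose that we do not give up. Then $R\ge3R_0/4\ge B$. Every leaf has a route, and $R_0\le8L\gamma B$, so
\[
R\le\phi\le2(Lm+1)kR_0\le\gamma^{O(1)}B.
\]
The maximum degree is at most $\max\{\Delta_0+1,\gamma k\}=\gamma^{O(1)}$. This proves~(i). For~(ii), take an assignment $\sigma$ that satisfies all constraints, and let $F$ consist of the remaining edges of the pools $(v,\sigma_v)$. Then $Y[F]$ contains a route of every leaf.

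It remains to prove~(iii). We say that a block {\em lies in} a set of paid edges if all of its draws belong to the set. The pool $(v,b)$ is {\em sparse} if, for every nonempty subset $S$ of the pool with $|S|\le n_v/\gamma$, fewer than $|S|/2$ blocks lie in $S$. This refers to the pools and blocks before any deletion.

\begin{lemma}
\label{lem:random}
With probability at least $7/10$, we do not give up and every pool is sparse.
\end{lemma}

\begin{proof}
We bound the probabilities of three bad events by $1/10$ each.

First fix a star. A cycle of length $2r$ through it consists of $2r$ distinct draws, which form $r$ pairs that must agree. We build the cycle by starting at the given star. Each time we leave a star we have at most $mM$ choices of a draw. For each of the first $r-1$ pairs, the second draw is one of at most $mMn_v$ draws from the same pool, and it agrees with the first with probability $1/n_v$. For the last pair, the second draw is one of at most $mM$ draws of the given star, and it agrees with probability at most $1/\tau$. So the expected number of such cycles is at most $(mM)^{2r}/\tau$. Summing over $r\le2\gamma+1$, the star is deleted with probability at most $1/40$. By Markov's inequality, more than a quarter of the stars are deleted with probability at most $1/10$.

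Next, the number of times that a paid edge is drawn is binomial with mean at most $mM$. It exceeds $\Delta_0$ with probability at most $(\mathrm{e}mM/\Delta_0)^{\Delta_0}\le2^{-\Delta_0}$. We take a union bound over the $|\Sigma|B$ paid edges.

Finally, fix a pool and a size $1\le i\le n_v/\gamma$. Let $x=i/n_v$ and $r=\lceil i/2\rceil$. The probability that $r$ blocks lie in some set of size $i$ is at most
\[
\binom{n_v}{i}\binom{Mn_v}{r}x^{mr}
\le\Bigl(\frac{\mathrm{e}^2}{x^2}\cdot\frac{2\mathrm{e}M}{x}\cdot x^m\Bigr)^r
\le x^r\le x^{i/2}\le\sqrt{i/\tau}\;2^{1-i}.
\]
The second inequality uses $x\le1/\gamma$ and the choice of $m$, and the last uses $x\le1/4$ and $n_v\ge\tau$. The sum over $i$ is at most $4/\sqrt\tau$, and there are $|\Sigma||\vars|\le\sqrt\tau/40$ pools.
\end{proof}

From now on we assume that the conclusion of Lemma~\ref{lem:random} holds, and we consider only the stars that were not deleted. In particular, no star draws the same edge twice.

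Let $F$ be a set of paid edges. A path in $Y[F]$ may get around a missing edge by following the routes of another star. To account for this we define the {\em closure} $\Fb$. Start with $F$, and as long as some block has exactly one edge outside the current set, add that edge. A leaf is {\em served} if all paid edges on one of its routes belong to $\Fb$.

\begin{lemma}
\label{lem:cut}
Every leaf that is not served is isolated by $F$.
\end{lemma}

\begin{proof}
Let $Y_j$ be the union of the routes of star $j$. These routes are disjoint except at terminals. Each free edge belongs to exactly one $Y_j$, and two different $Y_j$ intersect only in the paid edges, with their ends, that both stars drew.

Let $s$ be a leaf of star $j_0$ that is not served, and let $J$ be the set of stars within distance $2\gamma$ of $j_0$ in $I$. Along any path in $Y$, two successive free edges belong to the same star or to stars that share a paid edge. So a path of at most $\gamma$ edges from $s$ stays inside $\bigcup_{j\in J}Y_j$. Since $I$ has no cycle of length at most $4\gamma+2$, its ball of radius $2\gamma+1$ around $j_0$ is a tree. Hence, if we list $J$ in breadth-first order, each $Y_j$ after the first meets the earlier ones in exactly one paid edge, with its ends. We call this edge the parent of $j$.

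We color the vertices of $\bigcup_{j\in J}Y_j$ red and blue, in this order, so that every edge with ends of different colors is a paid edge outside $\Fb$. In $Y_{j_0}$, each route of $s$ has a first paid edge outside $\Fb$. We color the part of the route before this edge red, and we color the rest of $Y_{j_0}$ blue.

Now consider a later star $j$ with parent $e$. If the ends of $e$ have the same color, we give this color to all of $Y_j$. Otherwise $e\notin\Fb$. By the definition of the closure, the block of $j$ that contains $e$ contains another edge $e'\notin\Fb$. The part of the route between $e$ and $e'$ contains one end of $e$, and we give it the color of that end. We give the other color to the rest of $Y_j$. The only edges of $Y_j$ with ends of different colors are then $e$ and $e'$.

Since $F\subseteq\Fb$, every path of at most $\gamma$ edges from $s$ in $Y[F]$ is entirely red. All other terminals of $j_0$ are blue.
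\end{proof}

\begin{lemma}
\label{lem:count}
If $\Psi$ is unsatisfiable and $|F|\le\gamma B$, then at most $R/2$ leaves are served.
\end{lemma}

\begin{proof}
Call the pool $(v,b)$ {\em heavy} if it contains more than $n_v/(2\gamma)$ edges of $F$, and {\em light} otherwise.

Consider a light pool with $i$ edges of $F$. We claim that at most $i$ of its blocks lie in $\Fb$. If $i=0$, the closure adds nothing to the pool and the claim holds. Let $i\ge1$. Each edge added by the closure completes a new block. If $i$ edges were added to the pool, we would reach a set of size $2i\le n_v/\gamma$ in which $i$ blocks lie, contrary to sparsity. So $\Fb$ has fewer than $2i$ edges in the pool, and sparsity gives the claim. In total, at most $|F|\le\gamma B\le R_0/8$ blocks from light pools lie in $\Fb$.

Next let $\Lambda_v$ be the list of values $b$ for which $(v,b)$ is heavy. We have $\sum_v|\Lambda_v|\,d_v\tau/(2\gamma)\le|F|\le\gamma L\tau|\cons|$, that is,
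\[
\sum_vd_v|\Lambda_v|\le2L\gamma^2|\cons|.
\]
So at most $1/8$ of the constraints involve a variable whose list is longer than $16L\gamma^2$. Call a constraint {\em covered} if it has a satisfying assignment $a$ with $a_v\in\Lambda_v$ for each of its variables $v$. Assign to each variable a random value from its list, or an arbitrary value if the list is empty. A covered constraint with no long list is satisfied with probability at least $(16L\gamma^2)^{-L}$. The fraction of such constraints is therefore at most $\delta(16L\gamma^2)^L$, which is at most $1/8$ for large $N$. Hence at most $1/4$ of the constraints are covered, and they account for at most $R_0/4$ leaves.

Every other served leaf has a block from a light pool that lies in $\Fb$, and each block belongs to only one leaf. So at most $R_0/4+R_0/8\le R/2$ leaves are served.
\end{proof}

Lemmas~\ref{lem:random}, \ref{lem:cut}, and~\ref{lem:count} give~(iii), which completes the proof of Lemma~\ref{lem:template}.

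\section{A thickening without shortcuts}
\label{sec:thick}

In this section we prove Lemma~\ref{lem:thick}. For each $x\in V(Y)$ let $A_x$ be a copy of the additive group of $\mathbb F_q$. Let $\Gamma$ be the free product of the groups $A_x$, modulo the relations that $A_x$ and $A_y$ commute whenever $xy$ is a free edge. This is the {\em graph product} of the $A_x$ over the free edges, and we write it multiplicatively. An element of $\Gamma$ is {\em short} if it equals $a_0a_1\cdots a_r$, where $r\le\ell$, $a_i\in A_{x_i}$, and $x_0,\dots,x_r$ is a walk in $Y$. We need a small finite image of $\Gamma$ in which the short elements survive.

\begin{lemma}
\label{lem:quotient}
In time $(|V(Y)|(\Delta q)^\ell)^{O(1)}$ we can list the elements of a finite matrix group $Q$ and compute a homomorphism $\rho:\Gamma\to Q$ such that $\rho(w)\ne1$ for every short element $w\neq1$.
\end{lemma}

We first build $\Yh$ from this lemma and verify its properties. The proof of Lemma~\ref{lem:quotient} comes last.

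\subsection{Construction}

Let $Q_x=\rho(A_x)$. The elements of $A_x$ are short, and so are those of $A_xA_y$ for every edge $xy$ of $Y$. Hence $|Q_x|=q$, and $Q_x\cap Q_y=\{1\}$ for every edge $xy$. If the edge is free, then $Q_xQ_y$ is a subgroup of order $q^2$. The graph $\Yh$ is defined as follows.
\begin{itemize}
\item For $x\in V(Y)$ and $h\in Q$, the vertex $[x,h]$ is the pair $(x,hQ_x)$.
\item For each paid edge $e=xy$ and each $h\in Q$, the edge $e_h$ joins $[x,h]$ and $[y,h]$.
\item For each free edge $xy$ and each left coset $C$ of $Q_xQ_y$, there is a new vertex called a {\em hub}. It is joined by a spoke to each of the $2q$ distinct vertices $[x,h]$ and $[y,h]$ with $h\in C$.
\end{itemize}
Property~(a) is immediate. If $e_h$ and $e_{h'}$ have the same ends, then $h^{-1}h'\in Q_x\cap Q_y=\{1\}$. This gives~(b) and shows that $\Yh$ is simple. Each free edge has $|Q|/q^2$ hubs, and so $2|Q|/q$ spokes. Since every vertex of $Y$ has a free edge, we get~(c).

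\subsection{Analysis}

A {\em letter at $x$} is a nonidentity element of $A_x$. A word is a sequence of letters, and it is {\em reduced} if no shorter word represents the same element of $\Gamma$. We use Green's normal form theorem.

\begin{fact}[{\cite[Theorem 3.9]{Green90}}]
\label{fact:green}
A word is reduced if and only if, between any two of its letters at the same vertex $x$, there is a letter at a vertex that is neither $x$ nor a free neighbor of $x$. Any two reduced words for the same element are related by a sequence of swaps, each of which exchanges two consecutive letters whose vertices are free neighbors.
\end{fact}

For $w\ne1$, let $\first(w)$ be the set of vertices $x$ such that some reduced word for $w$ begins with a letter at $x$. The next lemma provides the projection onto a single copy of $Y$.

\begin{lemma}
\label{lem:project}
For every $w\ne1$, any two distinct vertices of $\first(w)$ are free neighbors. Moreover, for every vertex $x$ and every left coset $C$ of $A_x$ in $\Gamma$, there is a vertex $\pi(x,C)$ that belongs to $\first(w)$ for all $w\in C\setminus\{1\}$, and that equals $x$ if $1\in C$.
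\end{lemma}

\begin{proof}
Let $x,y\in\first(w)$ be distinct. In passing from a reduced word that begins at $x$ to one that begins at $y$, the first letter at $x$ and the first letter at $y$ must be swapped at some point. So $x$ and $y$ are free neighbors.

If $1\in C$, then the other elements of $C$ are letters at $x$, and we take $\pi(x,C)=x$. Otherwise, take a shortest word among all those that represent an element of $C$, and let $\pi(x,C)$ be the vertex of its first letter. We claim that appending a letter at $x$ to this word gives a reduced word. If not, then by Fact~\ref{fact:green} the word has a letter at $x$ that is followed only by letters at free neighbors of $x$. Removing that letter gives a shorter word for an element of $C$, a contradiction. Hence every element of $C$ has a reduced word that begins at $\pi(x,C)$.
\end{proof}

We can now prove property~(d). Consider a path of at most $\ell$ edges from $[x,h]$ to $[y,h]$ in $H$. We trace it with a token $(z,h')\in V(Y)\times Q$, which stands for the vertex $[z,h']$ and starts at $(x,h)$. The token has two kinds of moves. A {\em turn} by $a\in A_z$ takes it to $(z,h'\rho(a))$, which stands for the same vertex. A {\em step} along an edge $zz'$ of $Y$ takes it to $(z',h')$.

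If the path next uses an edge $e_{h''}$, then $h''\in h'Q_z$. We turn to $(z,h'')$ and step along $e$. Otherwise the path uses two spokes at a hub of some free edge $zz'$. It then arrives at $[z',h'\rho(aa')]$ or at $[z,h'\rho(aa')]$, for some $a\in A_z$ and $a'\in A_{z'}$. We turn by $a$, step to $z'$, and turn by $a'$. In the second case we also step back to $z$. At the end of the path we turn to $(y,h)$.

After merging consecutive turns, we have a walk $x=x_0,\dots,x_r=y$ in $Y$ with $r\le\ell$, and elements $a_i\in A_{x_i}$. Let $w_0=1$ and $w_{i+1}=w_ia_i$. Then $\rho(w_{r+1})=1$. Also, if $x_{i-1}x_i$ is a paid edge $e$, then $e_{h\rho(w_i)}\in H$. The element $w_{r+1}$ is short, so Lemma~\ref{lem:quotient} gives $w_{r+1}=1$ in $\Gamma$.

Let $C_i=w_iA_{x_i}$ and $y_i=\pi(x_i,C_i)$ for $0\le i\le r$. Since $w_0\in C_0$ and $w_{r+1}\in C_r$, we have $y_0=x$ and $y_r=y$. For $1\le i\le r$, the element $w_i$ belongs to both $C_{i-1}$ and $C_i$, and there are two cases.
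\begin{itemize}
\item If $w_i=1$, then $y_{i-1}=x_{i-1}$ and $y_i=x_i$. The edge between them is either free, or is a paid edge $e$ with $e_h\in H$.
\item If $w_i\ne1$, then $y_{i-1},y_i\in\first(w_i)$. So they are equal or are free neighbors.
\end{itemize}
Thus $y_0,\dots,y_r$ gives a walk of at most $\ell$ edges from $x$ to $y$ in $Y[F_h]$. This proves~(d).

\begin{proof}[Proof of Lemma~\ref{lem:quotient}]
There are at most $Z:=|V(Y)|(\ell+1)\Delta^\ell q^{\ell+1}$ products that define short elements. Let $K$ be the smallest field of characteristic $q$ with $|K|>\max\{|V(Y)|^2,(\ell+1)Z\}$. We take $Q=\SL_6(K)$, whose size is at most $|K|^{36}$. Let $\omega$ be a nondegenerate alternating form on $K^6$.

\medskip\noindent{\em Step 1: vectors.}
We choose vectors $u_x\in K^6$ such that any three or fewer of them are linearly independent, and
\begin{equation}
\label{eq:orth}
\omega(u_x,u_y)=0\quad\Longleftrightarrow\quad x=y\ \text{ or }\ xy\text{ is a free edge}.
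\end{equation}
We process $U$ first and then $W$, so that each vertex $x$ has at most two earlier free neighbors. Let $S$ be the orthogonal complement of their vectors, which has dimension at least $4$. We must pick $u_x\in S$ outside the span of any two or fewer earlier vectors, and outside $u_y^\perp$ for each earlier $y$ that is not a free neighbor of $x$. Each of these subspaces meets $S$ in a proper subspace. For the spans this is by dimension. For $u_y^\perp$ it holds because $S^\perp$ is spanned by at most two other earlier vectors, and so does not contain $u_y$. There are fewer than $|K|$ subspaces to avoid, so they do not cover $S$. We find $u_x$ by exhaustive search.

\medskip\noindent{\em Step 2: a representation.}
Define a matrix $N_x$ by $N_xz=\omega(u_x,z)u_x$. Then $N_xN_yz=\omega(u_x,u_y)\,\omega(u_y,z)\,u_x$. In particular, $N_xN_y=0$ when $x=y$ or $xy$ is a free edge. Let $\xi,\eta$ be indeterminates. Send the element $c\in\mathbb F_q$ of $A_x$ to $\mathrm{Id}+c\xi N_x$ if $x\in U$, and to $\mathrm{Id}+c\eta N_x$ if $x\in W$. This respects the relations of $\Gamma$, and so defines a homomorphism $\Phi:\Gamma\to\SL_6(K[\xi,\eta])$.

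\medskip\noindent{\em Step 3: $\Phi$ is injective.}
Let $\Gamma_W$ be the subgroup generated by the groups $A_y$ with $y\in W$. Given $w\ne1$, write
\[
w=b_0a_1b_1\cdots a_rb_r,
\]
where $b_i\in\Gamma_W$, each $a_i$ is a letter at some $x_i\in U$, and $r$ is as small as possible. Each $b_i$ is a product of letters at vertices $y_1,\dots,y_p\in W$ in which consecutive vertices are distinct. No free edge lies inside $W$, so $\omega(u_{y_j},u_{y_{j+1}})\ne0$ for all $j$ by~\eqref{eq:orth}.

If $r=0$, then $w=b_0$ and $p\ge1$. The coefficient of $\eta^p$ in $\Phi(w)$ is a nonzero multiple of $N_{y_1}\cdots N_{y_p}\ne0$, so $\Phi(w)\ne\mathrm{Id}$.

If $r\ge1$, then the coefficient of $\xi^r$ in $\Phi(w)$ is a nonzero multiple of
\[
\Phi(b_0)\,N_{x_1}\Phi(b_1)N_{x_2}\cdots N_{x_r}\,\Phi(b_r).
\]
The two outer factors are invertible. The product between them is the nonzero map $z\mapsto\omega(u_{x_r},z)u_{x_1}$ times $\theta_1\cdots\theta_{r-1}$, where
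\[
\theta_i=\omega\bigl(u_{x_i},\Phi(b_i)u_{x_{i+1}}\bigr)\in K[\eta].
\]
It suffices to show that each $\theta_i$ is nonzero. If $x_i\ne x_{i+1}$, its constant term is $\omega(u_{x_i},u_{x_{i+1}})$, which is nonzero because no free edge lies inside $U$.

Suppose that $x_i=x_{i+1}=x$. Some letter of $b_i$ is not at a free neighbor of $x$, since otherwise we could merge $a_i$ with $a_{i+1}$ and reduce $r$. The matrix of a letter at a free neighbor of $x$ fixes both the vector $u_x$ and the functional $\omega(u_x,\cdot)$. So we may strip such letters from both ends of $b_i$ without changing $\theta_i$. What remains is a nonempty product of letters at $y_1,\dots,y_p$, where neither $y_1$ nor $y_p$ is a free neighbor of $x$. The coefficient of $\eta^p$ in $\theta_i$ is then a nonzero multiple of
\[
\omega(u_x,u_{y_1})\,\omega(u_{y_1},u_{y_2})\cdots\omega(u_{y_p},u_x),
\]
which is nonzero by~\eqref{eq:orth}. So $\Phi(w)\ne\mathrm{Id}$ in this case too.

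\medskip\noindent{\em Step 4: evaluation.}
For each short $w\ne1$, pick a nonzero entry of $\Phi(w)-\mathrm{Id}$. It is a polynomial of total degree at most $\ell+1$. The product of these polynomials is nonzero and has degree at most $(\ell+1)Z<|K|$, so it does not vanish on all of $K^2$. We find a point where it is nonzero by computing $\Phi$ on all of the short products and trying every point. Evaluating $\Phi$ at this point gives $\rho$.
\end{proof}

This completes the proof of Lemma~\ref{lem:thick}, and with it the proofs of Theorems~\ref{thm:pairs} and~\ref{thm:rooted}.

\section{A matching approximation for unweighted graphs}
\label{sec:upper}

We finish by showing that Theorems~\ref{thm:pairs} and~\ref{thm:rooted} are tight for the class of instances on which they are proved. The algorithm adds tree edges for terminals that are far from the earlier terminals of their set, and the analysis packs disjoint balls around such terminals. Both ideas are from~\cite{BCU13}. We combine them with the girth argument for greedy spanners~\cite{ADDJS93}, which lets us trade size against stretch.

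\begin{theorem}
\label{thm:upper}
Sunflower instances on unweighted graphs with $V=\bigcup_jX_j$ have a deterministic polynomial time $O(\log g/\log\log g)$-approximation.
\end{theorem}

Let $d\ge2$ be the smallest integer with $d^d\ge g$, so that $d=O(\log g/\log\log g)$.

\begin{algorithm}
\caption{Greedy algorithm for unweighted sunflower instances}
\label{alg:greedy}
\begin{algorithmic}[1]
\STATE Let $H$ be the graph on $V$ with no edges.
\FOR{$j=1,\dots,g$}
\STATE Compute a $2$-approximate Steiner tree $S_j$ for $X_j$ in $G$, and root it arbitrarily.
\FOR{each non-root vertex $x$ of $S_j$, in preorder}
\IF{no earlier vertex of $S_j$ is within distance $2d$ of $x$ in $H$}
\STATE Add to $H$ the edge from $x$ to its parent, and call $x$ the {\em owner} of this edge.
\ENDIF
\ENDFOR
\STATE Join each non-root vertex of $S_j$ to an earlier one by a path of at most $2d$ edges in $H$.
\STATE Let $T_j$ be a spanning tree of the union of these paths.
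\ENDFOR
\RETURN $T_1,\dots,T_g$
\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:size}
At the end of Algorithm~\ref{alg:greedy} we have $|H|\le(d+2)n$.
\end{lemma}

\begin{proof}
When an edge is added, its ends are at distance more than $2d$. So $H$ has no cycle of length at most $2d+1$. The {\em ball} of an edge is the set of vertices within distance $d$ of its owner just before the edge is added. Call an edge {\em rich} if its ball has at least $g$ vertices, and {\em poor} otherwise.

Two edges added for the same $j$ have disjoint balls, since otherwise the later owner would have been within distance $2d$ of the earlier one. So each $j$ contributes at most $n/g$ rich edges, and there are at most $n$ in all.

Suppose that there are more than $(d+1)n$ poor edges. Then some of them form a subgraph of minimum degree at least $d+2$. Let $e$ be the last edge of this subgraph to be added. Just before that, the other edges of the subgraph were present, and they formed a graph of minimum degree at least $d+1$ with no cycle of length at most $2d+1$. So the ball of $e$ has at least $d^d\ge g$ vertices, a contradiction.
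\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $T_1^*,\dots,T_g^*$ be an optimal solution. Every vertex lies in a terminal set of size at least two, so $|\bigcup_jT_j^*|\ge n/2$. Lemma~\ref{lem:size} then gives $|\bigcup_jT_j|\le2(d+2)|\bigcup_jT_j^*|$. Also, $|T_j|\le2d|S_j|\le4d|T_j^*|$ for each $j$. Both terms of the sunflower objective are thus within a factor $4d$ of their values in the optimal solution.
\end{proof}

\end{document}
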